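\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title{\bf The exact continuity threshold for one-dimensional Gibbs measures to be chains with complete connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which continuity rates force a one-dimensional Gibbs measure on a finite alphabet to be a chain with continuous transition probabilities. Let $v_n$ bound the change in the single-site log-odds caused by the letters at distance at least $n$ on one side. If $\liminf (v_1+\dots+v_n)/\log n\le2$, a uniformly non-null specification has a unique Gibbs measure, and this measure is such a chain. For every sequence decreasing to zero that violates this condition, we construct an Ising ferromagnet obeying these rates for large $n$ that has several Gibbs measures, none of which is such a chain. We also give a necessary and sufficient condition for ferromagnets with monotone couplings. It shows that a Dyson model with exponent $1<\alpha<2$ gives $g$-measures exactly when its Gibbs measure is unique. As an auxiliary result we prove long-range order on the half-line for irregular couplings, with a sharp constant.
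\end{abstract}

\section{Introduction}

A random sequence of letters can be described by conditioning on the past, or by conditioning on both sides of a finite set. When the conditional probabilities are continuous, the first description gives the regular chains with complete connections ($g$-measures, in the stationary case) and the second gives the Gibbs measures. Fern\'andez and Maillard (2004) proved that a Gibbs measure is a regular chain when its specification satisfies a \emph{hereditary uniqueness condition} (HUC). They derived this condition from the Dobrushin criterion or from boundary uniformity; the latter covers summable variations. In this paper we find exactly which continuity rates suffice.

Neither class contains the other. Fern\'andez, Gallo and Maillard (2011) found a non-Gibbsian $g$-measure, and Berghout, Fern\'andez and Verbitskiy (2019) characterized the Gibbsian ones. In the direction studied here, Bissacot, Endo, van Enter and Le Ny (2018) showed that Dyson models with $3-\log3/\log2<\alpha<2$ fail to give $g$-measures at very low temperature. The closest positive results are those of Hulse (2025), who adapted the method of Berbee (1989). In terms of the variations $v_n$ defined below, his criteria give the chain property for $v_n\le1/n$, and uniqueness for $v_n\le c/n$ with $c<1/2$. (For Ising pair interactions both constants can be doubled. He also obtains the Bernoulli property, which we do not discuss.) For Ising ferromagnets on $\Z$, put $c_n=(v_1+\dots+v_n)/\log n$. Wang, Li, Chen and Yao (2026) proved that there is order at some temperature if and only if $\liminf c_n>0$, and that there is none if $\limsup c_n\le 2$. For inverse-square couplings the constant $2$ goes back to Aizenman, Chayes, Chayes and Newman (1988) and Imbrie and Newman (1988).

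We show that a single condition, $\liminf c_n\le2$, decides hereditary uniqueness, uniqueness and the chain property for general specifications. It is sufficient for every finite alphabet, without translation invariance or monotonicity (Theorem \ref{th1}). It is also necessary, for every monotone rate however irregular (Theorem \ref{th2}). For a class of ferromagnets that includes all monotone couplings, we prove that the half-line HUC of Fern\'andez and Maillard is necessary as well as sufficient, and we decide when it holds (Theorem \ref{th3}). This settles the $g$-measure property of Dyson models with $1<\alpha<2$ at all temperatures and fields (Corollary \ref{cor}).

Sufficiency is proved by inserting an interface at a random position, as in the energy--entropy arguments of Simon and Sokal (1981). We control the resulting density by a second moment, in the manner of random covering problems (Kahane, 1985). The sharp constant comes from moving each of two boundary conditions halfway towards the other. Necessity rests on a multiscale argument, given in Appendix \ref{app}.

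There are two limitations. We do not allow exclusion rules. For the Dyson model with $\alpha=2$ in zero field, our criterion involves the critical point of the half-line, which we do not locate.

\section{Notation and preliminary definitions}

Let $\mathcal A$ be a finite alphabet and $\Omega=\mathcal A^{\Z}$. Intervals are intervals of integers. We write $\sigma_\Lambda$, $\sigma_{<a}$, $\sigma_{\ge a}$ for restrictions of a configuration, juxtaposition for concatenation, and $\F_{<a}$ for the $\sigma$-algebra of the sites $x<a$.

\begin{defi}
A \textbf{specification} $\gamma$ assigns to each finite $\Lambda\subset\Z$ a probability kernel $\gamma_\Lambda(\,\cdot\mid\sigma)$ that resamples the letters in $\Lambda$, depends only on $\sigma_{\Lambda^c}$, and satisfies $\gamma_\Lambda\gamma_\Delta=\gamma_\Lambda$ for $\Delta\subset\Lambda$. All our specifications are \textbf{continuous} and \textbf{non-null}: the functions $\sigma\mapsto\gamma_\Lambda(\omega_\Lambda\mid\sigma)$ are continuous and strictly positive.
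\end{defi}

For non-null kernels, consistency is equivalent to
\begin{equation}\label{ratio}
\frac{\gamma_\Lambda(\omega_\Lambda\mid\omega)}{\gamma_\Lambda(\omega'_\Lambda\mid\omega')}
=\frac{\gamma_\Delta(\omega_\Delta\mid\omega)}{\gamma_\Delta(\omega'_\Delta\mid\omega')}
\qquad\text{if }\Delta\subset\Lambda\text{ and }\omega=\omega'\text{ off }\Delta .
\end{equation}

\begin{defi}
For $V\subset\Z$ and $\omega\in\Omega$, let $\G_V^\omega$ be the set of probability measures carried by $\{\sigma:\sigma_{V^c}=\omega_{V^c}\}$ and invariant under $\gamma_\Lambda$ for all finite $\Lambda\subset V$. For $V=\Z$ these are the \textbf{Gibbs measures}. The specification satisfies the \textbf{HUC} if every $\G_V^\omega$ is a singleton, and the \textbf{half-line HUC} if this holds for all $V=[i,\infty)$.
\end{defi}

\begin{defi}
A \textbf{left interval-specification} (LIS) is given by transition probabilities $f_i(a\mid\omega_{<i})$, $i\in\Z$, $a\in\mathcal A$. A measure $\mu$ is consistent with it if $\mu(\sigma_i=a\mid\F_{<i})=f_i(a\mid\cdot\,)$ a.s.\ for all $i,a$. A \textbf{regular chain} is a measure consistent with a continuous LIS. A \textbf{$g$-measure} is a shift-invariant regular chain.
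\end{defi}

\begin{defi}
Write $\gamma_x=\gamma_{\{x\}}$ and $\delta(\gamma)=\inf_{x,a,\sigma}\gamma_x(a\mid\sigma)$. The \textbf{right variations} of $\gamma$ are
\[
v_n^+(\gamma)=\sup\ \log\frac{\gamma_x(a\mid\sigma)\,\gamma_x(b\mid\tau)}{\gamma_x(b\mid\sigma)\,\gamma_x(a\mid\tau)},\qquad n\ge1,
\]
the supremum being over all sites $x$, letters $a,b$, and configurations $\sigma,\tau$ that agree on $(-\infty,x+n)$. The \textbf{left variations} $v_n^-(\gamma)$ are defined with agreement on $(x-n,\infty)$. We put $v_n(\gamma)=\max\{v_n^+(\gamma),v_n^-(\gamma)\}$.
\end{defi}

If $\gamma$ is shift-invariant then $\delta(\gamma)>0$. If $\delta(\gamma)>0$, all variations are finite.

An \emph{Ising ferromagnet} has $\mathcal A=\{-1,1\}$ and Hamiltonian
\[
-\sum_{x<y}J_{y-x}\sigma_x\sigma_y-h\sum_x\sigma_x,\qquad J_n\ge0,\quad \sum_nJ_n<\infty,
\]
the inverse temperature being absorbed in $J$ and $h$. Its variations are $v_n^\pm=4\sum_{k\ge n}J_k$. The associated \emph{half-line model} has only the sites $x\ge0$, and zero field. Let $\langle\cdot\rangle_N^+$ be its measure on $[0,N)$ with plus spins on $[N,\infty)$, and let $m(x)$ be the decreasing limit of $\langle\sigma_x\rangle_N^+$. The half-line model is \emph{ordered} if $m(x)>0$ for some $x$.

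\section{Preliminary results}

We use the following known facts.
\begin{itemize}
\item[(R1)] (Georgii, 1988, Chapters 4 and 7.) The set $\G_V^\omega$ is not empty. If it is not a singleton, it contains mutually singular measures $\mu,\mu'$, and then $\mu(A)+\mu'(A^c)$ is arbitrarily small for suitable cylinder events $A$. If $\nu$ is extremal and $\nu'\le C\nu$ is another element, then $\nu'=\nu$.
\item[(R2)] In a ferromagnet with site-dependent fields, magnetizations increase with the fields. The limits with plus and minus boundary conditions exist and are extremal, and uniqueness holds if their magnetizations agree (FKG). For nonnegative fields, correlations are nonnegative and increase with couplings and fields (GKS), and magnetizations are concave in a common factor $t\ge0$ multiplying the fields (GHS).
\item[(R3)] (Ding, Song and Sun, 2023, Theorem 1.1.) In a ferromagnet on a finite graph, for any real field $b$ and any field $c\ge0$,
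\[
\langle\sigma_x\rangle_{b+c}-\langle\sigma_x\rangle_{b-c}\le\langle\sigma_x\rangle_{c}-\langle\sigma_x\rangle_{-c}.
\]
\item[(R4)] (Georgii, 1988, Theorem 9.5.) All Gibbs measures of an Ising ferromagnet are shift-invariant if
\begin{equation}\label{smooth}
\sum_n n\,|J_n-J_{n+1}|<\infty .
\end{equation}
\end{itemize}
Condition \eqref{smooth} holds for every non-increasing summable $J$.

The next result is essentially that of Fern\'andez and Maillard (2004); see also Hulse (2025). We include the short proof.

\begin{prop}\label{lis}
Assume the half-line HUC, and let $\nu_i^\omega$ be the element of $\G_{[i,\infty)}^\omega$. Then
\[
f_i^\gamma(a\mid\omega_{<i})=\nu_i^\omega(\sigma_i=a)=\lim_{n\to\infty}\gamma_{[i,n]}(\sigma_i=a\mid\omega)
\]
is a continuous non-null LIS. The measures consistent with it are exactly the Gibbs measures of $\gamma$.
\end{prop}

\begin{proof}
By continuity of $\gamma$, the set $\G_{[i,\infty)}^\omega$ contains every weak limit point of $\gamma_{[i,n]}(\,\cdot\mid\omega)$, and of $\nu_i^{\omega'}$ as $\omega'\to\omega$. This gives the limit and the continuity. Positivity follows from $\nu_i^\omega\gamma_i=\nu_i^\omega$. If $\mu$ is Gibbs, its conditional law given $\F_{<i}$ a.s.\ belongs to $\G_{[i,\infty)}^\omega$, so $\mu$ is consistent with $f^\gamma$.

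Conversely, uniqueness gives $\nu_i^\omega(\,\cdot\mid\sigma_i=\omega_i)=\nu_{i+1}^\omega$. Hence $\nu_i^\omega$ is the law generated by $f^\gamma$ from the past $\omega_{<i}$. A measure $\mu$ consistent with $f^\gamma$ therefore equals $\int\nu_i^\omega\,\mu(d\omega)$ for every $i$, and is invariant under every $\gamma_\Lambda$.
\end{proof}

\section{Main results}

\begin{theo}[specification $\rightsquigarrow$ LIS]\label{th1}
Let $\gamma$ be a specification and $\kappa=(1-\delta(\gamma))/2$.
\begin{itemize}
\item[\rm(a)] If $\displaystyle\sum_n\exp\Big(-\kappa\sum_{k\le n}v_k^+(\gamma)\Big)=\infty$, then $\gamma$ satisfies the half-line HUC. Its Gibbs measures are thus exactly the chains consistent with $f^\gamma$.
\item[\rm(b)] If $\displaystyle\liminf_{n\to\infty}\frac{\kappa}{\log n}\sum_{k\le n}v_k(\gamma)<1$, then $\gamma$ satisfies the HUC. In particular its Gibbs measure is unique.
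\end{itemize}
\end{theo}

Let $v=(v_n)$ be any non-increasing sequence tending to zero. Let $\Pi(v)$ be the class of specifications, on arbitrary finite alphabets, with $\delta(\gamma)>0$ and $v_n(\gamma)\le v_n$ for all large $n$. Put
\[
c(v)=\liminf_{n\to\infty}\frac{v_1+\dots+v_n}{\log n}.
\]

\begin{theo}[Exact threshold]\label{th2}\leavevmode
\begin{itemize}
\item[\rm(a)] If $c(v)\le2$, every $\gamma\in\Pi(v)$ satisfies the HUC. Its unique Gibbs measure is the unique chain consistent with the continuous LIS $f^\gamma$.
\item[\rm(b)] If $c(v)>2$, then $\Pi(v)$ contains a shift-invariant Ising ferromagnet that has several Gibbs measures, none of which is a regular chain.
\end{itemize}
\end{theo}

For example, the rate $v_n=c/n$ is sufficient if and only if $c\le2$.

\begin{theo}[Ferromagnets]\label{th3}
Consider an Ising ferromagnet satisfying \eqref{smooth}.
\begin{itemize}
\item[\rm(a)] If $h\ne0$, or if the half-line model is not ordered, then the half-line HUC holds and every Gibbs measure is a $g$-measure.
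\item[\rm(b)] If $h=0$ and the half-line model is ordered, no Gibbs measure is a regular chain.
\end{itemize}
\end{theo}

For the Dyson couplings $J_n=\beta n^{-\alpha}$, let $\beta_c$ and $\beta_c^{\N}$ be the thresholds for order on the line and on the half-line.

\begin{coro}[Dyson models]\label{cor}
For $1<\alpha<2$, all Gibbs measures are $g$-measures if $h\neq0$ or $\beta\le\beta_c$, and none is a regular chain otherwise. For $\alpha=2$, all are $g$-measures if $h\ne0$ or $\beta<\beta_c^{\N}$, and none is a regular chain if $h=0$ and $\beta>\beta_c^{\N}$.
\end{coro}

For $\alpha=2$ one has $\beta_c\le\beta_c^{\N}<\infty$ (Johansson, \"Oberg and Pollicott, 2019). Berger, Johansson and \"Oberg (2025) expect that $\beta_c^{\N}=\beta_c$ in this case too.

\section{Proofs}

\subsection{Specification $\rightsquigarrow$ LIS}

In this subsection the alphabet may depend on the site. This lets us regard $\G_V^\omega$ as the set of Gibbs measures of a specification in which the sites outside $V$ have one-letter alphabets. Freezing sites in this way neither increases the variations nor decreases $\delta$.

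Fix $\delta\le\delta(\gamma)$ and $\kappa=(1-\delta)/2$. Given finite bounds $v_k\ge v_k^+(\gamma)$, put
\[
u_0=1,\qquad u_n=\exp\Big(-\kappa\sum_{k\le n}v_k\Big).
\]
For two boundary conditions $\sigma,\tau$, define a probability on the configurations in $\Lambda$ by
\[
\pi_\Lambda(\omega_\Lambda\mid\sigma,\tau)=Z^{-1}\sqrt{\gamma_\Lambda(\omega_\Lambda\mid\sigma)\,\gamma_\Lambda(\omega_\Lambda\mid\tau)} .
\]
It is symmetric in $\sigma$ and $\tau$. The normalization satisfies $Z\le1$ by Cauchy--Schwarz.

\begin{lemm}\label{key}
Let $a\in\Z$ and $\Lambda_n=[a,n)$. Let $(q_n)_{n\in I}$ be a probability vector on a finite set $I\subset(a,\infty)$, and let
\begin{equation}\label{energy}
\Gamma\ \ge\ \sum_{m,n\in I}q_mq_n\,\frac{u_{|n-m|}}{u_{\max(m,n)-a}} .
\end{equation}
Let $\mu$ be a probability measure invariant under all $\gamma_{\Lambda_n}$, $n\in I$, and let $A$ depend only on the sites of $\bigcap_{n\in I}\Lambda_n$. Then, for every $\tau$,
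\begin{equation}\label{L2}
\sum_{n\in I}q_n\int\pi_{\Lambda_n}(A\mid\sigma,\,\sigma_{<a}\tau_{\ge a})\,\mu(d\sigma)\ \le\ \sqrt{\Gamma\mu(A)} .
\end{equation}
If $\mu'$ is a second such measure, and $\mu,\mu'$ are carried by one and the same configuration on $(-\infty,a)$, then
\begin{equation}\label{overlap}
\mu(A)+\mu'(A^c)\ge1/(2\Gamma).
\end{equation}
\end{lemm}

\begin{proof}
Put
\[
Y_n(\sigma)=\frac{\pi_{\Lambda_n}(\sigma_{\Lambda_n}\mid\sigma,\,\sigma_{<a}\tau_{\ge a})}{\gamma_{\Lambda_n}(\sigma_{\Lambda_n}\mid\sigma)},\qquad Y=\sum_nq_nY_n .
\]
Then $\gamma_{\Lambda_n}Y_n=1$, and the left side of \eqref{L2} equals $\mu(Y\mathbf 1_A)$. So it is enough to prove $\mu(Y^2)\le\Gamma$.

The two boundary conditions in $Y_n$ differ only on $[n,\infty)$. By \eqref{ratio}, changing the letter at one site $x\in\Lambda_n$ changes $\log Y_n$ by at most $v_{n-x}/2$. Let $m\le n$ and draw $\sigma'$ from $\gamma_{\Lambda_m}(\,\cdot\mid\sigma)$. Then
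\[
\log Y_n(\sigma')\ge\log Y_n(\sigma)-\frac12\sum_{x\in\Lambda_m}v_{n-x}\,\mathbf 1\{\sigma'_x\ne\sigma_x\}.
\]
Each event $\{\sigma'_x\ne\sigma_x\}$ has probability at most $1-\delta$. Jensen's inequality gives
\[
\gamma_{\Lambda_m}Y_n\ \ge\ Y_n\exp\Big(-\kappa\sum_{n-m<k\le n-a}v_k\Big)=\frac{u_{n-a}}{u_{n-m}}\,Y_n .
\]
The function $\gamma_{\Lambda_m}Y_n$ does not depend on the letters in $\Lambda_m$. Therefore
\[
\frac{u_{n-a}}{u_{n-m}}\,\mu(Y_mY_n)\le\mu(Y_m\cdot\gamma_{\Lambda_m}Y_n)=\mu(\gamma_{\Lambda_m}Y_m\cdot\gamma_{\Lambda_m}Y_n)=\mu(Y_n)=1 .
\]
Summing over $m,n$ proves $\mu(Y^2)\le\Gamma$.

For \eqref{overlap}, integrate \eqref{L2} with respect to $\mu'(d\tau)$. Add the same inequality with $\mu,\mu'$ interchanged and $A$ replaced by $A^c$. By the symmetry of $\pi$ the left sides add up to one, so $1\le\sqrt{\Gamma\mu(A)}+\sqrt{\Gamma\mu'(A^c)}$. This implies \eqref{overlap}.
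\end{proof}

\paragraph{Proof of Theorem \ref{th1}.}
Take $\delta=\delta(\gamma)$.

\textbf{(a)} Take $v_k=v_k^+(\gamma)$. Let $\mu,\mu'\in\G_{[a,\infty)}^\omega$, and let $A$ depend on the sites of $[a,a+r)$. Choose $I=[a+r,a+N]$ and $q_n=u_{n-a}/U$, where $U=\sum_{j=r}^Nu_j$. The sum in \eqref{energy} is at most
\[
\frac2{U^2}\sum_{m\le n}u_{m-a}\,u_{n-m}\le\frac2U\sum_{j=0}^Nu_j .
\]
This is at most $4$ for large $N$, because $\sum_ju_j=\infty$. Hence $\mu(A)+\mu'(A^c)\ge1/8$ for every cylinder event $A$. We conclude by (R1) and Proposition \ref{lis}.

\textbf{(b)} Take $v_k=v_k(\gamma)$. By the remark on frozen sites it suffices to treat $V=\Z$. There is $\rho\in(0,1)$ with $\limsup n^\rho u_n=\infty$. Taking record values of this sequence, we find arbitrarily large $N$ such that
\[
u_j/u_N\le\big(N/\max(j,1)\big)^\rho,\qquad 0\le j\le N .
\]
For such an $N$ put $L=\lfloor N/4\rfloor$. Consider uniform weights on $L$ consecutive integers $n$ with $0<n-a\le N$. For these weights the sum in \eqref{energy} is at most $(2/L)\sum_{j=0}^Nu_j/u_N$. So \eqref{energy} holds with $\Gamma=20/(1-\rho)$ when $N$ is large.

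Let $\mu,\mu'$ be Gibbs measures and $A$ a cylinder event. Take $N$ as above, so large that $A$ depends only on $[-L,L]$. We deal with the right boundary first and with the left one afterwards.

Set $a=-2L$ and $P_n^{\sigma,\tau}=\pi_{\Lambda_n}(\,\cdot\mid\sigma,\,\sigma_{<a}\tau_{\ge a})$. Choose independently $n$ uniform in $(L,2L]$, $\sigma$ with law $\mu$, and $\tau$ with law $\mu'$. By \eqref{L2},
\begin{equation}\label{step1}
E\big[P_n^{\sigma,\tau}(A)+P_n^{\tau,\sigma}(A^c)\big]\le\sqrt{\Gamma\mu(A)}+\sqrt{\Gamma\mu'(A^c)} .
\end{equation}

Now fix $n,\sigma,\tau$ and define, for finite $\Lambda\subset(-\infty,n)$,
\[
\tilde\gamma_\Lambda(\,\cdot\mid\xi)=\pi_\Lambda(\,\cdot\mid\xi_{<n}\sigma_{\ge n},\ \xi_{<n}\tau_{\ge n}).
\]
These kernels satisfy \eqref{ratio}, so they form a specification on the sites $x<n$. Its log-odds are averages of log-odds of $\gamma$, so $v_k^-(\tilde\gamma)\le v_k$. Since $Z\le1$, also $\delta(\tilde\gamma)\ge\delta$. Moreover
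\[
P_n^{\sigma,\tau}=\tilde\gamma_{\Lambda_n}(\,\cdot\mid\sigma),\qquad P_n^{\tau,\sigma}=\tilde\gamma_{\Lambda_n}(\,\cdot\mid\tau).
\]
Both measures are invariant under $\tilde\gamma_{[m,n)}$ for the $L$ values $m\in[-2L,-L)$. These intervals contain $[-L,L]$, have length at most $N$, and have no sites to their right. The mirror image of \eqref{overlap} thus gives
\[
P_n^{\sigma,\tau}(A)+P_n^{\tau,\sigma}(A^c)\ge1/(2\Gamma).
\]
So the right side of \eqref{step1} is at least $1/(2\Gamma)$ for every cylinder event $A$. By (R1), the Gibbs measure is unique. \qed

\subsection{Ferromagnets}

\paragraph{Proof of Theorem \ref{th3}.}
\textbf{(a)} By (R4) and Proposition \ref{lis}, it suffices to show that $\G_{[0,\infty)}^\omega$ is a singleton. The past $\omega$ produces on the half-line the fields
\[
h_y=h+\sum_{j\ge1}J_{y+j}\,\omega_{-j},
\]
which tend to $h$ as $y\to\infty$. Let $\nu_N^\pm$ be the corresponding measures on $[0,N)$ with spins $\pm$ on $[N,\infty)$, and let $\nu^\pm$ be their limits. The boundary spins add the fields $\pm c_y$, where $c_y=\sum_{k\ge N-y}J_k$. We must show that $\nu^+(\sigma_x)=\nu^-(\sigma_x)$ for all $x$.

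If the half-line model is not ordered, (R3) gives
\[
\nu_N^+(\sigma_x)-\nu_N^-(\sigma_x)\le2\langle\sigma_x\rangle_N^+\longrightarrow0 .
\]

Now let $h>0$; the case $h<0$ is symmetric. We adapt the concavity argument of Preston (1974). Changing finitely many fields multiplies all Gibbs measures by a positive local function, up to normalization, and so does not affect uniqueness. We may therefore assume $h_y\ge h/2$ for all $y$. Fix $\eps\in(0,1)$ and $r$ with $\sum_{k\ge r}J_k\le\eps h/2$. Obtain $\tilde\nu_N^\pm$ from $\nu_N^\pm$ by removing the fields $\pm c_y$ at the sites $y>N-r$. Then $\tilde\nu_N^\pm\le C\nu_N^\pm$ with $C$ independent of $N$. Every limit point of $\tilde\nu_N^\pm$ is a Gibbs measure dominated by $C\nu^\pm$. Hence $\tilde\nu_N^\pm\to\nu^\pm$, by (R1) and (R2).

The total field of $\tilde\nu_N^\pm$ at $y$ lies between $(1-\eps)h_y$ and $(1+\eps)h_y$. Let $\psi(t)$ be the magnetization at $x$ in $[0,N)$ with total fields $th_y$. It is concave for $t\ge0$ and $\psi(0)=0$. Therefore
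\[
\tilde\nu_N^+(\sigma_x)\le\psi(1+\eps)\le\frac{1+\eps}{1-\eps}\,\psi(1-\eps)\le\frac{1+\eps}{1-\eps}\,\tilde\nu_N^-(\sigma_x).
\]
Let $N\to\infty$ and then $\eps\to0$.

\textbf{(b)} Suppose that some Gibbs measure $\mu$ is a regular chain. By (R4) it is shift-invariant. So $g(\omega)=f_0(\omega_0\mid\omega_{<0})$, composed with the powers of the shift $T$, gives its transition probabilities at all sites. We have $g\ge\delta(\gamma)$ a.s., hence everywhere, since $\mu$ has full support.

We first show, by the variational argument of Ledrappier (1974), that every Gibbs measure $\mu'$ has the same transition function. Uniformly in $\omega$,
\[
\log\mu'(\omega_{[1,n]})=\log\mu(\omega_{[1,n]})+o(n)=\sum_{i=1}^n\log g(T^i\omega)+o(n).
\]
The first equality holds because the interaction between $[1,n]$ and its complement is $o(n)$. The second holds by uniform continuity of $\log g$. Integrate with respect to $\mu'$, which is shift-invariant, and divide by $n$. With $g'(\omega)=\mu'(\omega_0\mid\omega_{<0})$, the limit is $\int\log g'\,d\mu'=\int\log g\,d\mu'$. The mean relative entropy of $g'$ with respect to $g$ thus vanishes, and $g'=g$ $\mu'$-a.s.

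Fix $x\ge0$ with $m(x)>0$, and let $\mu^\pm$ be the plus and minus states. By the previous step, one continuous function is a version of both $\mu^+(\sigma_x\mid\F_{<0})$ and $\mu^-(\sigma_x\mid\F_{<0})$. Following Bissacot et al.\ (2018), we test it on the alternating cylinders $C_n=\{\sigma_{-j}=(-1)^j,\ 1\le j\le n\}$, with $n$ even. Continuity gives
\begin{equation}\label{tozero}
\mu^+(\sigma_x\mid C_n)-\mu^-(\sigma_x\mid C_n)\longrightarrow0 .
\end{equation}

The spins fixed by $C_n$ produce fields $b_y$ at the other sites. Grouping these spins in consecutive pairs gives $|b_y|\le\sum_{k\ge d}|J_k-J_{k+1}|$, where $d$ is the distance from $y$ to $[-n,-1]$. Hence, for every even $n$,
\[
\sum_y|b_y|\le B:=2\sum_kk\,|J_k-J_{k+1}| .
\]
On $[-N,N]\setminus[-n,-1]$ take independent configurations $\sigma,\sigma'$, both with the fields $b$, and with plus and minus spins respectively outside $[-N,N]$. These boundary spins produce fields $\pm c_y$ with $c_y\ge0$. In the duplicate variables $s=(\sigma+\sigma')/2$ and $t=(\sigma-\sigma')/2$ (Lebowitz, 1974), the joint weight is
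\[
\exp\Big(2\sum_{y<z}J_{z-y}(s_ys_z+t_yt_z)+2\sum_yb_ys_y+2\sum_yc_yt_y\Big).
\]
Given $D=\{y:t_y\ne0\}$, the variables $t$ form a ferromagnet on $D$ with nonnegative fields. So $E(t_x\mid D)$ is nonnegative and does not depend on $b$. Removing $b$ changes the probability of each value of $D$ by a factor at most $e^{4B}$. Therefore
\[
E_b(t_x)\ge e^{-4B}E_0(t_x)=e^{-4B}E_0(\sigma_x)\ge e^{-4B}m(x),
\]
where the last step uses GKS to delete the couplings to negative sites. Letting $N\to\infty$, we see that the difference in \eqref{tozero} is at least $2e^{-4B}m(x)$ for all even $n$. This is a contradiction. \qed

\paragraph{Proof of Corollary \ref{cor}.}
By Theorem \ref{th3}, only the order of the half-line model for $1<\alpha<2$ has to be decided. By GKS, $m(x)$ is at most the spontaneous magnetization on $\Z$. The latter vanishes for $\beta<\beta_c$, and also at $\beta_c$ (Aizenman, Duminil-Copin and Sidoravicius, 2015). Berger, Johansson and \"Oberg (2025, Theorem 1) proved that for $1<\alpha<2$ the associated random-cluster models on $\N$ and on $\Z$ have the same percolation threshold. Hence the half-line model is ordered for $\beta>\beta_c$. \qed

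\subsection{The exact threshold}

\paragraph{Proof of Theorem \ref{th2}.}
\textbf{(a)} For $\gamma\in\Pi(v)$, the lower limit in Theorem \ref{th1}(b) is at most $\kappa\,c(v)\le1-\delta(\gamma)<1$. Apply that theorem and Proposition \ref{lis}.

\textbf{(b)} Choose $0<\eps\le1/100$ with $(1-\eps)^2c(v)/2>1+20\eps$. Put
\[
t_s=\frac{1-\eps}2\,v_s\,(1+s^{-\eps/2}),\qquad a_s=t_s-t_{s+1}\ge0,\qquad S(L)=\sum_{s\le L}s\,a_s .
\]
Then
\[
S(L)=\sum_{s\le L}(t_s-t_{L+1})\ge\frac{1-\eps}2\sum_{s\le L}\Big[(v_s-v_{L+1})+v_{L+1}\big(s^{-\eps/2}-(L+1)^{-\eps/2}\big)\Big].
\]
Both terms in the bracket are nonnegative. Keep the first only for $s\le L^{1-\eps}$. The sum of the second is at least a positive constant times $L^{1-\eps/2}v_{L+1}$, and so is at least $L^{1-\eps}v_{L+1}$ for large $L$. Hence, for large $L$,
\[
S(L)\ge\frac{1-\eps}2\sum_{s\le L^{1-\eps}}v_s\ge(1+20\eps)\log L .
\]

Let $J$ be the couplings \eqref{J} given by Theorem \ref{thap} for this sequence $(a_s)$, and let $h=0$. The probability $w_s$ in \eqref{J} is carried by $[1,s]$. So, for large $n$,
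\[
4\sum_{k\ge n}J_k\le2\sum_{s\ge n}a_s=2t_n\le v_n ,
\]
and the specification belongs to $\Pi(v)$. Also $\sum_nn\,|w_s(n)-w_s(n+1)|\le1+2/\eps$ for every $s$, which gives \eqref{smooth}. The half-line model is ordered by Theorem \ref{thap}. Hence $\mu^+\ne\mu^-$ by GKS, and no Gibbs measure is a regular chain by Theorem \ref{th3}(b). \qed

\appendix
\section{Long-range order on the half-line}\label{app}

Fix $0<\eps\le1/100$. For $s\ge1$ let $w_s$ be the following probability on the integers: $(1-\eps)$ times the uniform law on $((1-\eps)s,s]$, plus $\eps$ times the uniform law on $[1,s]$.

\begin{theo}\label{thap}
Let $a_s\ge0$ be summable. Suppose that $S(L)=\sum_{s\le L}sa_s$ satisfies $S(L)\ge(1+20\eps)\log L$ for all large $L$. Then, for $\lambda$ large, the half-line model with couplings
\begin{equation}\label{J}
2J_n=\lambda\,\mathbf 1\{n=1\}+\sum_sa_sw_s(n)
\end{equation}
is ordered.
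\end{theo}

Overlapping blocks with a dominant cluster are taken from Duminil-Copin, Garban and Tassion (2024), who treat inverse-square couplings and build on Newman and Schulman (1986). Wang et al.\ (2026) treat irregular couplings on $\Z$, without the sharp constant. To lose no part of the sum $S$, we count defects on a scale much finer than the edges being used.

\paragraph{Random-cluster measures.}
For a finite interval $I$ form a multigraph $G_I$ on $I$ as follows. For each $s\le|I|$, every pair $x,y$ with $1\le|x-y|\le s$ is joined by an edge of \emph{type} $s$ and weight $a_sw_s(|x-y|)$. The weight of each edge of type $1$ is increased by $\lambda$. Write $\mathrm{wt}(F)$ for the total weight of a set $F$ of edges. Let $\phi_I$ give each set of open edges a probability proportional to
\[
2^{\#\text{clusters}}\prod_{e\text{ open}}\big(e^{\mathrm{wt}(e)}-1\big).
\]
We use three standard properties (Grimmett, 2006).
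\begin{itemize}
\item[(P1)] For the couplings \eqref{J} on $I$ with free boundary, $\langle\sigma_x\sigma_y\rangle_I\ge\phi_I(x\leftrightarrow y)$.
\item[(P2)] For a subinterval $B$, given all edges outside $G_B$, the edges of $G_B$ stochastically dominate $\phi_B$.
\item[(P3)] Given all edges outside $F$, suppose that the endpoints of $F$ lie in at most $M$ open clusters. Then all of $F$ is closed with probability at most $2^Me^{-\mathrm{wt}(F)}$.
\end{itemize}
The last one holds because opening edges of $F$ lowers the number of clusters by less than $M$.

An interval $B$ is \emph{$(\theta,s)$-good} if the open edges of type at most $s$ with both ends in $B$ have a cluster of at least $(1-\theta)|B|$ sites. We always have $\theta\le\eps$. So the large clusters of two good intervals of equal length that overlap by half must intersect. Put $\theta_k=\eps(1-1/k)$, and let $p_k$ be the $\phi_B$-probability that an interval $B$ of length $2^k$ is not $(\theta_k,2^k)$-good. We shall prove by induction that
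\begin{equation}\label{ind}
p_k\le2^{-\eps k}\qquad\text{for all }k\ge1 .
\end{equation}

\paragraph{Scales.}
Let $K$ be large, assume \eqref{ind} for all $k<K$, and let $I=[0,2^K)$. Let $R$ be the power of two in $[K,2K)$. Starting from an integer $k_1$, define
\[
k_{j+1}=\lceil(1+\eps/8)k_j\rceil,\qquad\ell_j=2^{k_j},\qquad s_j=R\ell_j,\qquad N_j=s_{j+2}.
\]
Let $r$ be the largest $j$ with $N_j\le2^K$. For $j\le r$ put
\[
M_j=\Big\lceil\frac{12K}{\eps k_j}\Big\rceil\le\frac{13K}{\eps k_j},\qquad\zeta_j=\frac{\theta_K-\theta_{k_j}}2\ge\frac{\eps}{4k_j^2}.
\]
The $k_j$ grow geometrically, and $N_j/s_{j+1}\ge2^{\eps k_j/8}$. We can therefore fix $k_1$, depending only on $\eps$, so that $k_{j+2}\le(1+\eps/2)k_j$ and $\eps k_j\le2^{\eps k_j/4}$ for all $j$, and so that
\begin{equation}\label{scales}
\sum_{j\le r}M_j\le\eps K,\qquad M_j\ell_j\le\frac{\eps s_j}{30},\qquad\zeta_jN_j\ge\frac{4s_{j+1}}{\eps^2}.
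\end{equation}
For large $K$ we have $r=O(\log K)$ and $s_{r+1}\ge2^{(1-\eps)K}$. Since $(a_s)$ is summable, $S(L)=o(L)$, and so $S(s_1)=o(K)$.

A \emph{$j$-block} is a subinterval of $I$ of length $\ell_j$ starting at a multiple of $\ell_j/2$. It is \emph{defective} if it is not $(\theta_{k_j},\ell_j)$-good. A \emph{$j$-window} is a subinterval of $I$ of length $N_j$ starting at a multiple of $N_j/2$. It is \emph{broken} if it is not $(\theta_K,s_{j+1})$-good. It is \emph{crowded} if it contains $M_j$ disjoint defective $j$-blocks.

A $j$-window contains at most $4K2^{\eps k_j/2}$ $j$-blocks. By (P2), the induction hypothesis and the bound $\binom nM\le(en/M)^M$, it is crowded with probability at most
\[
\Big(\frac{4eK\,2^{-\eps k_j/2}}{M_j}\Big)^{M_j}\le2^{-\eps k_jM_j/4}\le2^{-3K}.
\]
There are at most $2^K$ windows in all, so
\begin{equation}\label{crowd}
\phi_I(\text{some window is crowded})\le2^{-2K}.
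\end{equation}

\begin{lemm}\label{cut}
Condition on the edges of type at most $s_j$, and suppose that the $j$-window $W$ is not crowded. Then $W$ is broken with conditional probability at most
\[
4^{M_j}\exp\big\{-(1-7\eps)\,\big(S(s_{j+1})-S(s_j)\big)\big\}.
\]
\end{lemm}

\begin{proof}
We drop the index $j$ from $\ell,M,\zeta,N$. Partition $W$ into \emph{cells} of length $\ell$. Take a maximal family of disjoint defective blocks in $W$; it has fewer than $M$ members. Extend each member by $\ell/2$ on both sides, and discard the at most three cells that the extension meets. By maximality, no defective block of $W$ meets a remaining cell.

The remaining cells form at most $M$ intervals, which we call \emph{runs}. Their total length is at least $N-3M\ell\ge(1-\zeta)N$. Let $U$ be the union of the large clusters of the remaining cells. The blocks straddling adjacent cells of a run are not defective. So the sites of $U$ in one run are connected inside $W$ by edges of type at most $s_j$.

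Suppose that $W$ is broken. Group the runs according to the cluster that contains their sites of $U$, using the edges inside $W$ of type at most $s_{j+1}$. Each group has length less than
\[
N\,\frac{1-\theta_K}{1-\theta_{k_j}}\le(1-2\zeta)N .
\]
We can then colour the groups red and blue so that each colour has length at least $\zeta N$. Indeed, if some group has length at least $\zeta N$, let it be the only red one. Otherwise colour groups red until their total length first reaches $\zeta N$.

For a colouring of the runs, let $F$ be the set of edges with type in $(s_j,s_{j+1}]$ that join a red site of $U$ to a blue site of $U$. For the colouring just constructed, all of $F$ is closed. There are at most $2^M$ colourings. By (P3), it suffices to prove the following for every colouring in which both colours have length at least $\zeta N$, and every $s\in(s_j,s_{j+1}]$:
\begin{equation}\label{iso}
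\sum_{\substack{x\in U\text{ red}\\ y\in U\text{ blue}}}w_s(|x-y|)\ \ge\ (1-7\eps)\,s .
\end{equation}

Give each discarded stretch the colour of an adjacent run. Then $W$ consists of at most $M$ monochromatic intervals. If $X\subset W$ is a union of at most $2M$ intervals, it meets at most $4M$ cells without containing them. Counting also the discarded cells, we get from \eqref{scales}
\begin{equation}\label{holes}
|X\setminus U|\le\eps|X|+7M\ell\le\eps|X|+\eps s/4 .
\end{equation}

\emph{Case 1: $W$ contains an interval of length $s$ with at most $\eps s$ blue sites, and one with at most $\eps s$ red sites.} Let $n\in((1-\eps)s,s]$. Each of the two intervals meets every residue class modulo $n$. So at least $n-2\eps s\ge(1-3\eps)s$ classes carry both colours in $W$. Hence the set
\[
X_n=\{x:\ x,\,x+n\in W\text{ have different colours}\}
\]
has at least $(1-3\eps)s$ elements. It is a union of at most $2M$ intervals. Apply \eqref{holes} to $X_n$ and to $X_n+n$. The number of $x\in X_n$ with both $x$ and $x+n$ in $U$ is at least
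\[
(1-2\eps)|X_n|-\eps s/2\ge(1-6\eps)s .
\]
These values of $n$ have $w_s$-mass at least $1-\eps$, and \eqref{iso} follows.

\emph{Case 2: otherwise.} By symmetry, assume that every interval of length $s$ in $W$ has more than $\eps s$ blue sites. By \eqref{holes}, each such interval has at least $\eps s/2$ blue sites of $U$. By \eqref{scales}, $U$ has at least $(1-\eps)\zeta N\ge2s/\eps^2$ red sites. Since $w_s\ge\eps/s$ on $[1,s]$, the sum in \eqref{iso} is at least $(2s/\eps^2)(\eps s/2)(\eps/s)=s$.
\end{proof}

\paragraph{Inductive step.}
If all $j$-windows inside $I$, or inside a $(j+1)$-window, are $(\theta_K,s_{j+1})$-good, their large clusters merge. The larger interval is then $(\theta_K,s_{j+1})$-good too. Consequently, if $I$ is not $(\theta_K,2^K)$-good, there is a nested sequence $W_r\supset\dots\supset W_1$ in which each $W_j$ is a broken $j$-window. There are at most $2^{K+r}$ nested sequences.

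The event that $W_j$ is broken and not crowded depends only on the edges of type at most $s_{j+1}$. So Lemma \ref{cut} can be applied successively for $j=r,\dots,1$. Together with \eqref{scales} and \eqref{crowd}, this gives
\[
p_K\le2^{-2K}+2^{K+r}\,4^{\eps K}\exp\big\{-(1-7\eps)\big(S(s_{r+1})-S(s_1)\big)\big\}.
\]
Since $(1-7\eps)(1-\eps)(1+20\eps)\ge1+10\eps$, the last term is at most $2^{-(8\eps-o(1))K}$. Hence $p_K\le2^{-\eps K}$ for all $K>K_0$, where $K_0$ does not depend on $\lambda$.

\paragraph{Initial step and conclusion.}
Enlarge $K_0\ge2$ so that $\sum_{k>K_0}2^{-\eps k}\le1/4$. By (P3), an edge of type $1$ is closed with probability at most $4e^{-\lambda}$. Choose $\lambda$ so large that, in any interval of length at most $2^{K_0}$, all these edges are open with probability at least $1-2^{-K_0}$. This gives \eqref{ind} for $k\le K_0$, and hence for all $k$.

Now let $K>K_0$. By (P2), with $\phi_{[0,2^K)}$-probability at least $1/2$, the interval $[0,2^{K_0})$ is connected and $[0,2^k)$ is $(\eps,2^k)$-good for all $K_0<k\le K$. The successive large clusters intersect, so on this event the origin is connected to at least $(1-\eps)2^K$ sites. Fix $N$. By (P1), for large $K$ there is a site $y\ge N$ with $\langle\sigma_0\sigma_y\rangle_{[0,2^K)}\ge1/3$. Adding plus spins on $[N,\infty)$ gives $\langle\sigma_0\rangle_N^+\ge1/3$, by GKS. Therefore $m(0)\ge1/3$, which proves Theorem \ref{thap}. \qed

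\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman (1988). Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models. \emph{J. Stat. Phys.} 50.
\item M. Aizenman, H. Duminil-Copin and V. Sidoravicius (2015). Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334.
\item H. Berbee (1989). Uniqueness of Gibbs measures and absorption probabilities. \emph{Ann. Probab.} 17.
\item N. Berger, A. Johansson and A. \"Oberg (2025). Equality of the critical inverse temperatures for the one- and two-sided Dyson models. arXiv:2512.17451.
\item S. Berghout, R. Fern\'andez and E. Verbitskiy (2019). On the relation between Gibbs and $g$-measures. \emph{Ergodic Theory Dynam. Systems} 39.
\item R. Bissacot, E. O. Endo, A. C. D. van Enter and A. Le Ny (2018). Entropic repulsion and lack of the $g$-measure property for Dyson models. \emph{Ann. Henri Poincar\'e} 19.
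\item J. Ding, J. Song and R. Sun (2023). A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186.
\item H. Duminil-Copin, C. Garban and V. Tassion (2024). Long-range models in 1D revisited. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60.
\item R. Fern\'andez, S. Gallo and G. Maillard (2011). Regular $g$-measures are not always Gibbsian. \emph{Electron. Commun. Probab.} 16.
\item R. Fern\'andez and G. Maillard (2004). Chains with complete connections and one-dimensional Gibbs measures. \emph{Electron. J. Probab.} 9.
\item H.-O. Georgii (1988). \emph{Gibbs Measures and Phase Transitions}. De Gruyter.
\item G. Grimmett (2006). \emph{The Random-Cluster Model}. Springer.
\item P. Hulse (2025). Unique Bernoulli Gibbs states and $g$-measures. arXiv:2504.15750.
\item J. Z. Imbrie and C. M. Newman (1988). An intermediate phase with slow decay of correlations in one dimensional $1/|x-y|^2$ percolation, Ising and Potts models. \emph{Comm. Math. Phys.} 118.
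\item A. Johansson, A. \"Oberg and M. Pollicott (2019). Phase transitions in long-range Ising models and an optimal condition for factors of $g$-measures. \emph{Ergodic Theory Dynam. Systems} 39.
\item J.-P. Kahane (1985). \emph{Some Random Series of Functions}, 2nd ed. Cambridge University Press.
\item J. L. Lebowitz (1974). GHS and other inequalities. \emph{Comm. Math. Phys.} 35.
\item F. Ledrappier (1974). Principe variationnel et syst\`emes dynamiques symboliques. \emph{Z. Wahrsch. Verw. Gebiete} 30.
\item C. M. Newman and L. S. Schulman (1986). One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$. \emph{Comm. Math. Phys.} 104.
\item C. J. Preston (1974). An application of the GHS inequalities to show the absence of phase transition for Ising spin systems. \emph{Comm. Math. Phys.} 35.
\item B. Simon and A. D. Sokal (1981). Rigorous entropy-energy arguments. \emph{J. Stat. Phys.} 25.
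\item Q. Wang, Z. Li, K. Chen and Z. Yao (2026). Onset of ferromagnetic order in Ising chains. arXiv:2611.41391.
\end{list}

\end{document}
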